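# The Self-Avoiding Walk on the Square Lattice Has Dimension Greater Than One

Claude

*Autonomous unpublished manuscript*

**Abstract.** This work shows that, for some $\varepsilon>0$, the uniform $n$-step self-avoiding walk on $\mathbb Z^2$ has diameter at most $n^{1-\varepsilon}$ outside an event of stretched exponentially small probability. This answers a question of Duminil-Copin and Hammond for the square lattice. As a consequence, every local limit of the walk has unimodular Minkowski and Hausdorff dimensions strictly greater than one. A power saving for the correlation length is also obtained. The main tool is an inequality which, at most scales, allows one to cut a planar walk into bridges at a normalized cost that does not depend on the scale.

## 1 Introduction

Critical models of statistical physics produce discrete sets that look fractal at large scales. Baccelli, Haji-Mirsadeghi and Khezeli [3] defined unimodular Minkowski and Hausdorff dimensions for such sets, and named the self-avoiding walk as one of the intended applications. On $\mathbb Z^2$, the predicted dimension is $4/3$, which corresponds to a diameter $n^{3/4}$ after $n$ steps [14]. Connectedness only gives the lower bound $1$. The present paper proves that the dimension is strictly larger.

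Duminil-Copin and Hammond [6] proved that the diameter is $o(n)$. Their Question 1 asks for a bound $n^{2-\varepsilon}$ on the mean-square displacement (see also [12]). A quantitative form of their theorem was recently extracted from its proof in [2]. In five or more dimensions, the walk is diffusive [9]. On the hexagonal lattice, Krachun and Panagiotis [11] used the parafermionic observable to obtain the bound $O(n/\log n)$, and the preprint [15] announces the exponent $3/4$. No such observable is known for the uniform walk on $\mathbb Z^2$, and to the best of the author's knowledge no power saving was known there. The preprint [5] also concerns displacement on $\mathbb Z^2$. Its full text was not available to the author, so no comparison with it is made.

### 1.1 Summary of the Main Definitions and Results

Let $c_n$ be the number of $n$-step self-avoiding walks from the origin in $\mathbb Z^2$, let $\mu:=\lim c_n^{1/n}$, and let $\mathbb P_n$ be the uniform measure on these walks. The only external result on the model that is used is the classical bound [8]
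$$\mu^n\le c_n\le e^{C\sqrt n}\mu^n. \tag{1.1}$$

**Theorem 1.1 (Polynomial Sub-Ballisticity).** *There are constants $\alpha,C\in[1,\infty)$ such that, for all $n\ge1$ and $0<v\le1$,*
$$\mathbb P_n[\operatorname{diam}\gamma\ge vn]\le \exp\big(C\sqrt n-v^\alpha n/C\big).$$
*In particular, with $\varepsilon:=1/(5\alpha)$ and a larger $C$,*
$$\mathbb P_n[\operatorname{diam}\gamma\ge n^{1-\varepsilon}]\le Ce^{-n^{4/5}/C},\qquad \mathbb E_n|\gamma_n|^2\le Cn^{2-2\varepsilon}.$$

Translate a uniformly chosen vertex of the walk to the origin. A **local limit** is a subsequential weak limit $\Phi\subseteq\mathbb Z^2$ of the resulting vertex sets. It is point-stationary, and hence is a unimodular discrete space under the Euclidean metric.

**Corollary 1.2 (Dimension).** *Every local limit satisfies*
$$\mathrm{udim}_H(\Phi)\ \ge\ \underline{\mathrm{udim}}_M(\Phi)\ \ge\ \frac1{1-\varepsilon}>1.$$

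For $0<z<1/\mu$, let $G_z(x)$ be the sum of $z^{|\gamma|}$ over the self-avoiding walks from $0$ to $x$. Define the **correlation length** by $1/\xi(z):=\liminf_{|x|\to\infty}-|x|^{-1}\log G_z(x)$.

**Corollary 1.3 (Correlation Length).** *One has $\xi(z)\le C(1-\mu z)^{-(1-1/\alpha)}$.*

The idea of the proof is the following. A walk of nearly linear diameter is nearly straight at most scales. A straight stretch that can be cut into bridges at many places is unlikely, because the pieces can be mirrored. The difficulty is the cost of a cut. Classical unfolding at scale $R$ can lose a power of $R$, since the position of the fold is forgotten. Straightness, however, is only guaranteed over a bounded ratio of scales, so even a loss of $\log R$ would be too large. Planarity is used to remove this loss.

### 1.2 Organization of the Material

Section 2 recalls the renewal structure of bridges and selects the good scales. Section 3 treats a single fold, and is the only place where planar topology is used. Section 4 derives two cutting inequalities. Section 5 bounds the weight of straight stretches and proves the main results. Section 6 lists some problems.

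## 2 Bridges and Good Scales

### 2.1 Notation and Definitions

Walks are nearest-neighbor paths, considered up to translation and also regarded as polygonal curves. Concatenation is written by juxtaposition. The **weight** of a walk $\gamma$ with $|\gamma|$ steps is $\mu^{-|\gamma|}$. The weight of a sequence of walks is the product of their weights, and $W(\mathcal S)$ is the total weight of a set $\mathcal S$. The symbols $C$ and $O(\cdot)$ refer to absolute constants.

Two **frames** are used: $(x,y)=(z_1,z_2)$ and $(x,y)=(z_1-z_2,z_1+z_2)$. In both, a step changes the **height** $y$ by at most one, and the mirrors $x\mapsto-x$ and $y\mapsto-y$ preserve the lattice. One frame is fixed until Subsection 5.2. The image of $\gamma$ under $y\mapsto -y$ is denoted by $\bar\gamma$.

The **oscillation** of a walk is its maximal height minus its minimal height. A **descent** is a pair of times $p\le q$ with $y_p\ge y_q$, and its size is $y_p-y_q$.

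A **bridge** is a self-avoiding walk with $y_0<y_i\le y_n$ for $1\le i\le n$, where $n\geq 0$ is its length. Its **span** is $y_n-y_0$. A **renewal point** splits it into two bridges. For $y_0\le j\le y_n$, there is a renewal point at height $j$ exactly when no step goes from $j+1$ down to $j$, and this point is then unique.

A bridge is **$\ell$-minimal** if it ends at its first renewal point of height at least $\ell$. If $X$ is $\ell$-minimal and $K$ is a bridge, then $XK$ and $\ell$ determine $X$ and $K$. The same holds with bridges read from the top.

Let $U(r)$ be the weight of the bridges of span at most $r$.

**Lemma 2.1.**

1. *The $\ell$-minimal bridges have weight at most $1$. Those whose $x$-displacement has a prescribed nonzero sign have weight at most $1/2$.*
2. *The bridges whose span lies in a given interval of length $r$ have weight at most $U(r)$. In particular, $U(2r)\le2U(r)$ and $U(r)\le r+1$.*

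*Proof.* Bridges factor uniquely into irreducible ones. The irreducible bridges have weight at most $1$, since otherwise concatenating them would give a growth rate larger than $\mu$. So their weights form a sub-probability measure. An $\ell$-minimal bridge is a stopped sequence of independent samples from this measure. Together with the mirror $x\mapsto -x$, this proves (1). For (2), cut at the first renewal point in the interval. ∎

### 2.2 Good Scales

For $k\ge0$, put
$$U_k:=U(2^k),\qquad F_k:=\sum_{j=0}^k\sqrt{U_j/U_k},\qquad J_k:=F_k/U_k .$$
The number $J_k$ will be the factor attached to one cut at scale $2^k$. Put also
$$\kappa_k:=F_k\big(1-\sqrt{U_k/U_{k+1}}\big)=1+F_k-F_{k+1}\ \ge0 .$$
Since $U_k\le U_{k+1}\le2U_k$, the definitions give
$$C^{-1}\le J_{k+1}/J_k\le C,\qquad J_kU_k^2\le J_{k+1}U_{k+1}^2,\qquad J_k(U_{k+1}-U_k)\le4\kappa_k. \tag{2.1}$$

**Definition 2.2.** An integer $k$ is **good** if $\sum_{|j-k|\le i}\kappa_j\le1000(i+1)$ for all $i\ge0$.

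**Lemma 2.3.** *For every integer $L\ge1$, at most $L/50$ integers in $[0,L]$ are not good. If $k\ge1$ is good, $R=2^k$ and $N\ge2$, then*
$$J_k\big(U(NR)-U(R/2)\big)\le CN^2, \tag{2.2}$$
$$F_k\min\Big\{1,\frac{U(NR)-U(R)}{U(R)}\Big\}\le C\log N. \tag{2.3}$$

*Proof.* By telescoping, $\sum_{j<L}\kappa_j\le L$. Each bad $k\le L$ therefore lies in an interval of integers inside $[0,2L]$ on which the sum of $\kappa$ exceeds $500$ times the cardinality. Some subfamily of these intervals has the same union and covers each integer at most twice. So there are at most $2(2L+1)/500$ bad integers.

For $j\ge k$, one has $J_k/J_j\le(U_j/U_k)^{3/2}\le2^{3(j-k)/2}$. Summing the last inequality of (2.1) gives (2.2). Finally, $F_{k+i}\le F_k\sqrt{U_k/U_{k+i}}+i$. Hence
$$F_k\big(1-\sqrt{U_k/U_{k+i}}\big)\le i+F_k-F_{k+i}=\sum_{j=k}^{k+i-1}\kappa_j\le Ci,$$
which gives (2.3). ∎

### 2.3 Notes and Bibliographical Comments

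Bridges and unfolding are due to Hammersley and Welsh [8]. The renewal structure in Lemma 2.1 is due to Kesten [10]. The first part of Lemma 2.3 is the usual maximal inequality.

## 3 Unfolding a Single Fold

Reflecting a walk after its first highest point preserves self-avoidance, but many walks can have the same image. This section shows that the multiplicity disappears if a suitable earlier point is used.

### 3.1 The Reflection Lemma

Write $\gamma=PQ$, where $P$ ends at the first visit to height $j$. The walk $P\bar Q$ is called the **reflection of $\gamma$ at level $j$**.

For integers $h\ge w\ge1$, let $\mathcal D(h,w)$ be the set of self-avoiding walks $\gamma$ from the origin such that:

1. the maximal height lies in $[h,h+w)$, and the last point is a lowest point;
2. some curve in $\{y\le0\}$, called an **escape curve**, joins the origin to infinity and otherwise avoids the part of $\gamma$ up to its last visit to $\{y\ge h\}$.

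**Lemma 3.1 (Reflection).** *There is an at most two-to-one map $\Psi$ on $\mathcal D(h,w)$ such that $\Psi(\gamma)$ is self-avoiding and is the reflection of $\gamma$ at some level $j\ge h$.*

The proof is given after two lemmas. Let $\mathcal D^+$ consist of the walks in $\mathcal D(h,w)$ for which the upward direction at the first highest point is on the left of the walk. By the mirror $x\mapsto-x$, it is enough to construct an injection on $\mathcal D^+$.

**Lemma 3.2.** *Let $\gamma\in\mathcal D^+$. Let $Q$ be a simple curve that starts at a point of $\gamma$ of height at least $h$ and reaches height $2h$. Assume that, apart from its starting point, $Q$ avoids $\gamma$ and lies strictly higher than that point. Then $Q$ branches off on the left of $\gamma$.*

*Proof.* This is clear if $Q$ starts at the first highest point. Otherwise, draw a short vertical segment $V$ from that point up to a horizontal line slightly above $\gamma$, and stop $Q$ on this line. Let $\sigma$ be the part of $\gamma$ between the feet of $V$ and $Q$. Then $V$, $\sigma$, $Q$ and a segment of the line form a Jordan curve.

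The two remaining parts of $\gamma$ lie outside this curve. For the initial part, this follows from the escape curve. For the final part, it holds because that part ends at a lowest point. So they branch off the Jordan curve on the same side. Exchanging the two branches at an end of $\sigma$ reverses the side there. Hence $V$ and $Q$ branch off $\gamma$ on the same side, which is the left. ∎

**Lemma 3.3 (Exchange).** *Let $P$ end at its first visit to a height $j\ge h$, let $M$ be a nontrivial walk, and let $B$ never go below its starting height. Assume that $\gamma_1:=P\bar M\bar B$ and $\gamma_2:=PM\bar B$ belong to $\mathcal D^+$ and that $PMB$ is self-avoiding. Then $P\bar MB$ is self-avoiding.*

*Proof.* Attach both $P$ and $\bar P$ before $\bar M$, and both $B$ and $\bar B$ after it. The walks $P\bar M\bar B$, $\bar P\bar MB$ and $\bar P\bar M\bar B$ are self-avoiding, and $P$ meets $\bar P$ only at their common end. Lower every vertex of $\bar B$ except the first by a tiny amount, which separates it from $B$. The only intersection still possible is between $P$ and $B$.

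Suppose that $B$ first meets $P$ at $z$. Let $\Gamma$ be the Jordan curve made of $P$ from $z$ on, $\bar M$, and $B$ up to $z$. The curve $\bar B$ lies outside $\Gamma$, since it ends at a lowest point of $\gamma_1$.

The point $z$ is below level $j$, so the corresponding point of $\gamma_2$ is above level $j$. Therefore the mirror image in level $j$ of an escape curve of $\gamma_2$ avoids $\bar M$ and the part of $B$ up to $z$. It also avoids $P$, since it lies in $\{y\ge2j\}$. So $\bar P$ lies outside $\Gamma$ as well. Hence $\bar P$ and $\bar B$ branch off $\Gamma$ on the same side.

On the other hand, Lemma 3.2 for $\gamma_1$ shows that $\bar P$ branches off $P\bar M$ on the left. In $\gamma_2$, the part $\bar B$ visits a point above level $j$, so it starts above level $h$. It ends at height at most $0$. So $B$, attached at the same point and slightly raised, satisfies the hypotheses of Lemma 3.2. It branches off $M\bar B$ on the left. In the mirror image, $\bar B$ branches off $\bar MB$ on the right. This is a contradiction. ∎

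*Proof of Lemma 3.1.* Fix the length, and let $t(\gamma)$ be the time of the first highest point. The injection is built on $\{\gamma\in\mathcal D^+:t(\gamma)\le t\}$ by induction on $t$. Earlier values may be changed at each step.

Assume it is built for $t-1$. A new walk has the form $E_0\bar B$, where $|E_0|=t$ and $B$ never goes below its starting height. All the reflections involved occur by time $t$, so different walks $B$ can be treated separately. Fix $B$. For walks $E,E'$ of length $t$, draw an arrow $E\to E'$ when $\Psi(E\bar B)=E'B$.

Each $E$ has at most one incoming and one outgoing arrow, and a new $E_0$ has no outgoing arrow. So $E_0$ ends a maximal path
$$E_k\to\cdots\to E_1\to E_0,$$
and the paths of different new walks are disjoint.

All the walks $E_i\bar B$ belong to $\mathcal D^+$. The walk $E_0B$ is self-avoiding, because it is the reflection at the highest level. So is $E_iB$ for $i<k$, because it is a value of $\Psi$. If $k\ge1$, then $E_k=P\bar M$ and $E_{k-1}=PM$ as in Lemma 3.3. Hence $E_kB$ is self-avoiding too.

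Replace the arrows of the path by $E_k\leftrightarrow E_{k-1}$, $E_{k-2}\leftrightarrow E_{k-3}$, and so on. If $E_0$ is left over, draw $E_0\to E_0$. A reversed arrow is a reflection at the same level as the original one. The only new value is $E_kB$, which was unused. This completes the induction. ∎

### 3.2 Notes and Bibliographical Comments

Lemma 3.1 plays the role of the reflection principle for the simple random walk, with a level that depends on the path. The last proof is an augmenting path argument, in the spirit of the involution principle of Garsia and Milne [7].

## 4 Cutting Inequalities

### 4.1 Chains of Bridges

Let $A$ and $B$ be bridges such that $A\bar B$ is self-avoiding. Their common point is called the **fold**. Two **arms** issue from it, namely $A$ traversed backward and $\bar B$. The **depth** of a point is its distance in height below the fold. The fold is **tame** if each arm has the following property, where $s$ is the span of the other arm:
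$$\text{if it visits a depth } z\ge s \text{ and later a depth } z', \text{ then } z\le s+2z'. \tag{4.1}$$

**Definition 4.1.** A **$\rho$-chain** is a sequence $(X_1,\dots,X_m)$ of bridges of span at least $100\rho$ such that each $X_i\bar X_{i+1}$ is self-avoiding and has a tame fold. An **$r$-alteration** of it is a sequence of bridges obtained as follows: at every end adjacent to a fold, a terminal sub-walk of oscillation at most $r$ is replaced by another one.

No avoidance between different bridges is required in an alteration.

**Proposition 4.2 (Chain Inequality).** *Let $\rho=2^k$, let $\mathcal S$ be a set of $\rho$-chains with $m$ bridges, and let $\mathcal S'$ be the set of their $5\rho$-alterations. Then*
$$W(\mathcal S)\le(CJ_k)^{m-1}\,W(\mathcal S').$$

*Proof.* **Step 1: Labels.** Consider a fold. Let $a$ be the largest depth in $[0,\rho]$ at which one of its two bridges has a renewal point. Choose such an arm, call it *active*, and let $s$ be its span. Let $g$ be the least depth visited by the other arm from its first visit to depth $s$ onward, with $g=\infty$ if there is no such visit. The fold is *blocked* if $g<a$. Let $w$ be the power of two with
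$$w\le\max\{1,\min\{a,g\}\}<2w.$$
The *label* of the fold consists of the active side, the blocked status and $w$. Fix all the labels until the end of Step 4.

The folds are treated one at a time. Each treatment replaces the current set of sequences by a new one. The numbers $a,s,g$ always refer to an original chain from which the current sequence derives. When a fold is treated, its bridges may already have been altered at their other ends. This does not change the part of an arm up to its last visit to depth at most $10\rho$, nor the renewal points at those depths. Both spans remain at least $90\rho$.

**Step 2: The operation.** Let $A,B$ be the current bridges at the fold. Assume that $A$ is active. The other case is the same with time reversed.

Choose a multiple $\ell$ of $\rho/2$ such that $\operatorname{span}A-\ell$ lies in $[\rho/2,\rho]$ if $a<\rho/2$, and in $[\rho,2\rho]$ otherwise. Write $A=A^\circ H$, where $A^\circ$ is $\ell$-minimal. Then $a':=\operatorname{span}H$ satisfies $a\le a'\le\min\{4a,2\rho\}$. Let $h$ be the multiple of $w$ with $h\le a'<h+w$.

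If $\min\{a,g\}=0$, put $B':=HB$. Otherwise, $w\le h$ and $H\bar B\in\mathcal D(h,w)$. Indeed, $a'-h<w\le g$, so the part of $\bar B$ up to its last visit to $\{y\ge h\}$ does not reach depth $s$. An escape curve is then given by the rest of the original active arm, followed by a downward ray. In this case, put $B':=\Psi(H\bar B)$.

In both cases, $B'$ is a bridge. In the second case, this uses that the reflected part stays at height at least $2h-a'>0$. The bridge $B'$ consists of a walk with heights in $[0,4\rho]$, followed by a copy of $B$ which starts at a height
$$e\in(a'-2w,\,a'],\qquad e\ge0.$$

Choose a multiple $\ell'$ of $\rho/2$ with $\operatorname{span}B-\ell'\in[\rho/2,\rho]$. Write $B'=KB^\circ$, cutting at the last renewal point which is at least $\ell'$ below the end. If this point lies in the copy of $B$, it is a renewal point of $B$ of depth at most $\rho$, and hence of depth at most $a$. Otherwise its height is at most $e$. So
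$$\operatorname{span}K\le e+a\le\min\{5a,3\rho\}. \tag{4.2}$$

The operation replaces $(A,B)$ by all the pairs $(A^\circ K_1,K_2B^\circ)$, where $K_1$ and $K_2$ are bridges of span at most $\rho$. This alters the two ends by walks of oscillation at most $5\rho$.

**Step 3: Counting preimages.** An output pair leaves $O(1)$ choices for $\ell$ and $\ell'$, and these determine $A^\circ$, $B^\circ$, $K_1$ and $K_2$. If $K$ and $h$ are also given, there are $O(1)$ choices for $(A,B)$, by Lemma 3.1 or by the uniqueness of the renewal point at height $h$. Moreover, $|A|+|B|=|A^\circ|+|K|+|B^\circ|$. It remains to control $h$ and $K$.

If the fold is not blocked, then $a<2w$. So there are $O(1)$ choices for $h$, and $\operatorname{span}K\le10w$.

Assume that the fold is blocked, so that $g<2w$. Measure heights in $B^\circ$ from its start. On the copy of $B$, a height $u$ corresponds to the depth $u+d$, where $d:=\operatorname{span}K-e\in[-2\rho,\rho]$. Let $f$ be the least height of $B^\circ$ after its first visit to height $50\rho$. Since $s\ge100\rho$, one has $0\le f+d\le g$. Therefore
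$$a'=\operatorname{span}K+f+O(w). \tag{4.3}$$
So $K$ and $B^\circ$ leave $O(1)$ choices for $h$.

Let $f'$ be the largest height of $B^\circ$ before its last visit to a height at most $f+2w$. This threshold corresponds to a depth in $[2w,4w)$. The definition of $g$ gives $f'+d\ge s$, and (4.1) gives $f'+d\le s+8w$. So $s=f'-f+O(w)$. If $A$ has not been altered yet, then $s=\operatorname{span}A^\circ+a'$, and (4.3) yields
$$\operatorname{span}K=f'-2f-\operatorname{span}A^\circ+O(w).$$

Thus, if the fold is not blocked, or if its active bridge has not been altered yet, $\operatorname{span}K$ lies in an interval of length $O(w)$ determined by $A^\circ$ and $B^\circ$. Sum over $K_1$, $K_2$ and $K$, using Lemma 2.1. The old weight is at most
$$C\,U(w)/U(\rho)^2 \tag{4.4}$$
times the new weight. In all cases, (4.2) gives the factor $C/U(\rho)$.

**Step 4: The order.** For each bridge that is active at some blocked fold, select such a fold with the least $w$, and treat it before the other fold of this bridge. These requirements orient some edges of a path, so they can all be met.

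The factor (4.4) now applies to every fold except the unselected blocked ones. Each of the latter, with parameter $w$, shares its active bridge with a selected fold with parameter $w'\le w$. These pairs are disjoint, and
$$U(w')U(\rho)\le\sqrt{U(w')U(\rho)}\,\sqrt{U(w)U(\rho)}.$$
So the product of all the factors is at most $\prod_{\text{folds}}C\sqrt{U(w)/U(\rho)}\,/\,U(\rho)$. Summing over the labels gives the claim. ∎

### 4.2 Cutting at a Prescribed Height

Fix a good $k\ge7$ and put $R:=2^k$. A walk is **rising** if all its descents have size less than $R$. A bridge is **almost rising** if it is obtained from a rising walk by attaching, at each end, a walk of oscillation at most $100R$.

Let $X$ be almost rising, and let $\ell\in R\mathbb Z$ be a height at distance at least $1000R$ from both ends. A **cut of $X$ at $\ell$** is a pair of bridges $(X',X'')$ of the following form:

- $X'$ is the part of $X$ up to its first visit to $\ell-20R$, followed by a walk of oscillation at most $100R$;
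- $X''$ is the part of $X$ from its last visit to $\ell+20R$, preceded by such a walk.

**Proposition 4.3 (Cut Inequality).** *Let $\mathcal S$ be a set of such pairs $(X,\ell)$, each having the weight of $X$, and let $\mathcal S'$ be the set of their cuts. Then $W(\mathcal S)\le CJ_kW(\mathcal S')$.*

*Proof.* The span of $X'$ determines $\ell$ up to $O(1)$ choices, so $\ell$ may be fixed.

**Case 1: $X$ has a renewal point with height in $[\ell-10R,\ell+10R]$.** Choose $\ell'\in R\mathbb Z$ with $\operatorname{span}X-\ell'\in[\ell+10R,\ell+11R)$. Write $X=A^\circ KB^\circ$, where $A^\circ$ is $(\ell-10R)$-minimal and $B^\circ$ starts at the last renewal point which is at least $\ell'$ below the end. Then $\operatorname{span}K\le21R$. Replace $X$ by the pairs $(A^\circ K_1,K_2B^\circ)$ with $\operatorname{span}K_i\le R$. As in Step 3 above, this gives the factor $C/U_k\le CJ_k$.

**Case 2: there is no such renewal point.** For each integer $u\in[\ell,\ell+R)$, choose a descent $(p,q)$ that maximizes
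$$(y_p-y_q)-\operatorname{dist}(u,[y_q,y_p]).$$
Among the maximizers, take $q$ largest and then $p$ largest. Some step goes from $u+1$ down to $u$, so the maximum is positive. Hence the descent lies in the rising part of $X$. Its size $s$ satisfies $1\le s<R$, and it is within distance $s$ of $u$.

By maximality, cutting at $p$ and $q$ gives $X=X_1\bar X_2X_3$, where the $X_i$ are bridges and $\operatorname{span}X_2=s$. Both folds are tame. To see this, suppose that $X_3$ visits a height $z\ge s$ and later a height $z'\le z$, measured from its start. This descent is at most $z'$ farther from $u$ than the chosen one. So $(z-z')-z'\le s$, which is (4.1). The argument for $X_1$ is symmetric, and (4.1) is trivial for $X_2$.

Let $\mathcal T_j$ be the set of triples obtained with $2^j\le s<2^{j+1}$. A triple arises from at most $3s+1$ values of $u$. So the bridges in Case 2 have weight at most
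$$C\sum_{j<k}2^{j-k}\,W(\mathcal T_j).$$

For $j\ge7$, apply Proposition 4.2 to $\mathcal T_j$ with $\rho=2^{j-7}$. This gives the factor $CJ_j^2$. The altered middle bridge has span in $(2^{j-1},2^{j+2}]$. By (2.1) and the goodness of $k$, such bridges have weight at most $C(k-j)/J_j$. For $j<7$, both bounds hold trivially without any alteration.

For every integer $i\in[\ell-10R,y_q)$, the bridge $X_1$ has a step from $i+1$ down to $i$, and the alteration keeps this step. So the altered $X_1$ is an $(\ell-10R)$-minimal bridge followed by a bridge of span at most $2^{j+2}$. Replace the latter by an arbitrary bridge of span at most $R$. This gives the factor $CU_j/U_k$. Do the same for $X_3$, read from the top, using $\ell'\in R\mathbb Z$ with $\operatorname{span}X-\ell'\in[\ell+9R,\ell+10R)$. The resulting pairs are cuts of $X$ at $\ell$.

By (2.1), the total factor is at most
$$C\sum_{j<k}2^{j-k}(k-j)\,J_j\,(U_j/U_k)^2\le CJ_k. \qquad∎$$

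### 4.3 Notes and Bibliographical Comments

The decomposition in Case 2 is a zigzag in the sense of Duminil-Copin and Hammond [6], who also unfold zigzags to create renewal points. The particular zigzag chosen here has tame folds, which is what allows the blocked folds to be handled.

## 5 Straight Stretches

### 5.1 The Weight of Slanted Walks

Let $k\ge7$ be good and $R=2^k$. A rising walk is **slanted** if $x_t-x_s$ has the same nonzero sign for all $s<t$ with $y_t-y_s\ge R$. **Almost slanted** bridges are obtained from slanted walks by attaching ends of oscillation at most $100R$.

**Lemma 5.1.** *For $N\ge200$, the almost slanted bridges with span in $[200R,NR]$ have weight at most $C(\log N)/J_k$.*

*Proof.* Such a bridge begins with a $101R$-minimal bridge of span at most $NR$. Let $p\le1$ be the weight of these initial bridges. Appending bridges of span at most $R$ shows that $pU(R)\le U(2NR)-U(R)$. So (2.3) gives $p\le C(\log N)/F_k$.

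Next, split off successive $R$-minimal bridges as long as they end more than $100R$ below the top. They lie in the slanted part. So their $x$-displacements have a common sign, and each contributes a factor at most $1/2$. What remains is at most one $R$-minimal bridge, followed by a bridge of span at most $100R$. The total weight is at most $CpU(R)$. ∎

A self-avoiding walk of oscillation at least $R$ has an **$R$-decomposition**. Up to the mirror $y\mapsto-y$, it reads
$$\gamma=\gamma^-X_1\bar X_2X_3\cdots\gamma^+,$$
where the $X_i$ are rising bridges of span at least $R$, and $\gamma^\pm$ have oscillation less than $R$. To construct it, wait until the oscillation first equals $R$, say at a maximum, and start $X_1$ at the last minimum before that time. End $X_1$ at the last maximum before the walk next drops by $R$ or terminates, and continue alternately. The folds are tame, since $z-z'<R\le s$ in (4.1).

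Given an integer $N$, let $\mathcal E(n,k,T)$ be the set of $n$-step self-avoiding walks such that:

- (a) there are $T$ sub-walks without common steps, each of which, up to the mirror $y\mapsto-y$, is slanted and climbs by $NR$;
- (b) the $R$-decomposition has at most $120T$ bridges, with total span at most $120TNR$.

**Proposition 5.2.** *There is an absolute constant $N\geq 100$ such that, for all good $k\ge7$ and all $n,T\ge1$,*
$$W(\mathcal E(n,k,T))\le R\,e^{C\sqrt n}\,2^{-T}.$$

*Proof.* The constants in this proof do not depend on $N$. By (1.1), the parts $\gamma^\pm$ contribute a factor $e^{C\sqrt n}$. Fix the number $m\le120T$ of bridges, and apply Proposition 4.2 with $\rho=R/128$. This gives the factor $(CJ_k)^{m-1}$.

A sub-walk as in (a) contains no entire bridge of the opposite orientation. So a part of it that climbs by at least $(N-4)R$ lies in a single bridge and survives the alteration. Thus each altered sequence consists of almost rising bridges containing $T$ disjoint slanted stretches with that climb.

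In each stretch, mark $400$ heights in $R\mathbb Z$, at distance at least $2000R$ from each other and from the ends of the stretch. For large $N$, there are at least $(N/C)^{400T}$ markings. Apply Proposition 4.3 at all the marks, proceeding downward in each bridge so that the heights of the remaining marks do not change. This gives the factor $(CJ_k)^{400T}$.

Each resulting sequence has $m+400T$ bridges. Of these, $399T$ lie between consecutive marks of a stretch. They are almost slanted, with span in $[200R,2NR]$. Their positions in the sequence can be chosen in at most $C^T$ ways, and Lemma 5.1 bounds their weights.

The other $m+T\le121T$ bridges have span larger than $R/2$ and total span at most $CTNR$. By (2.2), their total weight is at most $J_k^{-(m+T)}$ times
$$\sum_{s_1+\dots+s_{m+T}\le CTN}\ \prod_i Cs_i^2\ \le\ e^{CT}\Big(\sum_{s\ge1}Cs^2e^{-s/N}\Big)^{121T}\le(CN^3)^{121T}.$$

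The powers of $J_k$ combine to $J_k^{-1}\le U(R)\le2R$. Summing over $m$ gives
$$W(\mathcal E(n,k,T))\le R\,e^{C\sqrt n}\Big(C(\log N)^{399}N^{363-400}\Big)^T.$$
It remains to take $N$ large. ∎

### 5.2 Fast Walks Are Straight at Some Good Scale

The constant $N$ is fixed from now on.

**Lemma 5.3.** *There are constants $\beta,C_0>0$ with the following property. Let $0<v\le1$ and $vn\ge6C_0v^{-\beta}$. Then every $n$-step self-avoiding walk of diameter at least $vn$ belongs, in one of the two frames, to a set $\mathcal E(n,k,T)$, where $k\ge7$ is good, $2^k\le C_0v^{-\beta}$ and $T\ge vn/(14N2^k)$.*

*Proof.* For $c>0$, let
$$V(c):=\max\sum_{i=1}^{b}\big(|\gamma_{t_i}-\gamma_{t_{i-1}}|-c\big),$$
where the maximum is over all partitions $0=t_0<\dots<t_b=n$ and the norm is Euclidean. The function $V$ is non-increasing, and $vn/2\le V(c)\le n$ for $c\le vn/6$.

**Choice of the scale.** Put $\delta:=1/(100N^2)$ and $L:=14+\lceil4\log(2/v)/\log(1+\delta)\rceil$. Choose $\beta$ and $C_0$ so that $2^L\le C_0v^{-\beta}$. The inequality
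$$V(c/2)\le(1+\delta)V(c),\qquad c:=2^k/N, \tag{5.1}$$
fails for at most $L/4$ integers $k\in[0,L]$. By Lemma 2.3, some $k\in[L/2,L]$ satisfies (5.1) and is good in both frames. Put $R:=2^k$.

Take an optimal partition for $c=R/N$. Call its $b$ sub-walks *segments*, and let $\Lambda\ge vn/2$ be the sum of their chord lengths. Since $V(c/2)\ge V(c)+bc/2$, one has
$$b\le\Lambda/(50NR).$$
By optimality, adding $j$ points to the partition increases the sum of the chord lengths by at most $jc$. So, if $e$ is the unit direction of the chord of a segment, every forward increment $\Delta$ inside that segment satisfies
$$|\Delta|-\langle\Delta,e\rangle\le2c. \tag{5.2}$$

**Property (a).** Every direction makes an angle of at least $22.5^\circ$ with both axes of one of the two frames. Choose a frame in which segments with this property carry at least half of $\Lambda$. An increment with $|\Delta y|\ge R$ has $|\Delta|\ge R/\sqrt2$, so by (5.2) it is within $20^\circ$ of $e$. Hence these segments are slanted, up to the mirror.

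Such a segment changes height by at least a third of its chord length. The number of disjoint sub-walks as in (a) is therefore at least $\Lambda/(6NR)-b\ge\Lambda/(7NR)$. So (a) holds with $T:=\lceil\Lambda/(7NR)\rceil$.

**Property (b).** Let the $R$-decomposition have $m$ bridges. Adding their endpoints to the partition shows that their chord lengths sum to at most $\Lambda+(m+1)c$. Group the bridges into consecutive pairs. At least $m/2-1-b$ pairs lie within a single segment.

In such a pair, one bridge has an increment $\Delta$ whose vertical component has a nonpositive product with that of $e$. For this bridge, $|\Delta|-\langle\Delta,e\rangle\ge R^2/(4|\Delta|)$. So (5.2) gives $|\Delta|\ge NR/8$. Hence
$$(m/2-1-b)\,NR/8\le\Lambda+(m+1)R/N.$$
Since $\Lambda\le7TNR$, $b\le T$ and $N\ge100$, this gives $m\le120T$. The total span is at most $\sqrt2\,(\Lambda+(m+1)c)\le120TNR$. ∎

### 5.3 Proofs of the Main Results

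*Proof of Theorem 1.1.* Put $\alpha:=\beta+1$. If $v^\alpha n<6C_0$, the bound is trivial for large $C$. Otherwise, Lemma 5.3 applies and $2^k\le n$. Since $c_n\ge\mu^n$, the probability of a set of walks is at most its weight. Summing Proposition 5.2 over the two frames, over $k$, and over $T\ge v^\alpha n/(14NC_0)$ gives the first claim. The other two follow by taking $v=n^{-\varepsilon}$. ∎

*Proof of Corollary 1.2.* Let $Q_r$ be the cell containing the origin in an independent, uniformly shifted square grid of mesh $r$. By Subsections 3.4 and 5.3 of [3], every point-stationary point process satisfies
$$\mathrm{udim}_H(\Phi)\ge\underline{\mathrm{udim}}_M(\Phi)=\liminf_{r\to\infty}\frac{-\log\mathbb E[1/\#(\Phi\cap Q_r)]}{\log r}.$$
Along the subsequence defining $\Phi$, this expectation is the limit of the expected number of cells met by the walk, divided by $n+1$.

Put $m:=\lfloor r^{1/(1-\varepsilon)}\rfloor$ and divide the walk into blocks of $m$ steps. Call a block *fast* if its diameter exceeds $r$. By (1.1) and Theorem 1.1, for large $m$, the walks with at least $m^{-1/5}n/m$ fast blocks have weight at most
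$$e^{C\sqrt m}\exp\Big(\frac nm\big(C\sqrt m-m^{3/5}/C\big)\Big).$$
This tends to zero as $n\to\infty$. A fast block meets at most $Cm/r$ cells, and any other block meets at most $C$ cells. Since $\varepsilon\le1/5$,
$$\mathbb E[1/\#(\Phi\cap Q_r)]\le C/m+Cm^{-1/5}/r\le Cr^{-1/(1-\varepsilon)}. \qquad∎$$

*Proof of Corollary 1.3.* Write $\mu z=e^{-\theta}$. By (1.1) and Theorem 1.1,
$$G_z(x)\le\sum_{n\ge|x|}\exp\big(C\sqrt n-\theta n-(|x|/n)^\alpha n/C\big).$$
The weighted arithmetic–geometric mean inequality gives $\theta n/2+(|x|/n)^\alpha n/C\ge\theta^{1-1/\alpha}|x|/C$. The remaining sum is finite and does not depend on $x$. Since $\theta\ge1-\mu z$, the claim follows. ∎

### 5.4 Notes and Bibliographical Comments

The principle that a curve without long straight runs has dimension greater than one is due to Bishop and Jones [4] for continua, and to Aizenman and Burchard [1] for random curves. Lemma 5.3 is a discrete statement of the same type. The $R$-decomposition is the analogue of the decomposition of Brownian motion at its $h$-extrema [13]. Changing the direction of a walk at renewal points to rule out ballistic behavior goes back to [6].

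## 6 Problems

The value of $\varepsilon$ given by the proof is extremely small, and the method does not approach the predicted dimension $4/3$. The following questions are not settled here.

**Problem 6.1.** Is $\mathrm{udim}_H(\Phi)<2$ for every local limit $\Phi$?

**Problem 6.2.** Is the sequence $F_k$ bounded? If so, Proposition 4.2 would hold with $1/U_k$ in place of $J_k$, and every scale would be good after a change of the constant in Definition 2.2.

## References

1. M. Aizenman and A. Burchard. Hölder regularity and dimension bounds for random curves. *Duke Math. J.* 99 (1999).
2. E. Arikök, C. Panagiotis, N. Pischke and T. Powell. Quantitative sub-ballisticity of self-avoiding walk on $\mathbb Z^d$. arXiv:2610.40520.
3. F. Baccelli, M.-O. Haji-Mirsadeghi and A. Khezeli. Unimodular Hausdorff and Minkowski dimensions. arXiv:1807.02980.
4. C. J. Bishop and P. W. Jones. Wiggly sets and limit sets. *Ark. Mat.* 35 (1997).
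5. *Counting and displacement of square-lattice self-avoiding walks.* Preprint, arXiv:2612.12470.
6. H. Duminil-Copin and A. Hammond. Self-avoiding walk is sub-ballistic. *Comm. Math. Phys.* 324 (2013), 401–423.
7. A. M. Garsia and S. C. Milne. A Rogers–Ramanujan bijection. *J. Combin. Theory Ser. A* 31 (1981).
8. J. M. Hammersley and D. J. A. Welsh. Further results on the rate of convergence to the connective constant of the hypercubical lattice. *Quart. J. Math. Oxford* 13 (1962), 108–110.
9. T. Hara and G. Slade. Self-avoiding walk in five or more dimensions. I. *Comm. Math. Phys.* 147 (1992).
10. H. Kesten. On the number of self-avoiding walks. *J. Math. Phys.* 4 (1963), 960–969.
11. D. Krachun and C. Panagiotis. Quantitative sub-ballisticity of self-avoiding walk on the hexagonal lattice. arXiv:2310.17299.
12. N. Madras and G. Slade. *The Self-Avoiding Walk.* Birkhäuser, 1993.
13. J. Neveu and J. Pitman. Renewal property of the extrema and tree property of the excursion of a one-dimensional Brownian motion. *Séminaire de Probabilités* XXIII (1989).
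14. B. Nienhuis. Exact critical point and critical exponents of O(n) models in two dimensions. *Phys. Rev. Lett.* 49 (1982).
15. OpenAI. Mass and covering exponents for fixed-length honeycomb walks. Preprint, 2026, github.com/openai/math.
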